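\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Thin one-phase critical points]{Partial regularity for all critical points of the thin one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary of a $C^{0,1/2}$ critical point of the thin one-phase functional in $\R^{n+1}$ is smooth outside a closed set of Hausdorff dimension at most $n-2$. This bound is sharp. No minimality, stability or non-degeneracy is assumed, and the result applies to arbitrary limits of boundary reaction problems of combustion type.
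\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with critical points of the thin one-phase functional
\begin{equation}\label{E}
E(u,B_1):=\int_{B_1}|\nabla u|^2\,dX+\frac\pi2\,\mathcal H^n\big(\{(x,0)\in B_1:\ u(x,0)>0\}\big).
\end{equation}
Here $X=(x,y)\in\R^n\times\R$ with $n\ge2$. The constant is chosen so that
$$U(X):=\operatorname{Re}\sqrt{x_n+iy}$$
is critical. We are interested in the free boundary
$$F(u):=\p_{\R^n}\{x:\ u(x,0)>0\}\cap\B_1,\qquad \B_1:=B_1\cap\{y=0\}.$$

Caffarelli, Roquejoffre and Sire \cite{CRS} introduced $E$ as the Bernoulli functional for the half Laplacian. For viscosity solutions, flat free boundaries are $C^{1,\alpha}$ by a theorem of De Silva and Roquejoffre \cite{DR}, and they are smooth by the work of De Silva and Savin \cite{DS2,DS3}. For minimizers no flatness has to be assumed: the free boundary is smooth outside a set of dimension at most $n-3$, see \cite{DS1}, and \cite{EKPSS} for partial regularity with other powers of the Laplacian. De Silva and Savin \cite{DS4} extended this bound to almost minimizers, and Fern\'andez-Real and Ros-Oton \cite{FR} studied stable cones.

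The partial regularity theorems just quoted rest on the non-degeneracy estimate $\sup_{B_r(x_0)}u\ge c\,r^{1/2}$ at free boundary points, which comes from an energy comparison. For critical points there is no such uniform estimate. The functions
\begin{equation}\label{slab}
\sqrt{\delta/2}\ \operatorname{Re}\,\operatorname{arccosh}\frac{x_n+iy}{\delta}
\end{equation}
are classical solutions with zero set $\{|x_n|\le\delta,\ y=0\}$, and they tend to $0$ as $\delta\to0$. To our knowledge, no partial regularity theorem was available for general critical points.

For the classical Bernoulli problem, Kriventsov and Weiss \cite{KW} proved that free boundaries of critical points are rectifiable and have finite measure. There, however, the points with blow-up $\alpha|x_n|$ may carry positive $\mathcal H^{n-1}$ measure. As with points of higher multiplicity of a stationary varifold, no regularity theorem seems to be known near them. We show that in the thin problem this obstruction is absent.

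We use the thin version of the notion of solution in \cite{W,KW}. A vector field $Y\in C^1_c(B_1;\R^{n+1})$ is \emph{admissible} if it is tangent to $\{y=0\}$. We write $Z(u):=\{(x,0):u(x,0)=0\}$.

\begin{defn}\label{def}
A pair $(u,\chi)$ is a \emph{variational solution} in $B_1$ if
\begin{enumerate}
\item $u\in H^1_{loc}(B_1)\cap C^{0,1/2}_{loc}(B_1)$, $u\ge0$, and $\Delta u=0$ in $B_1\setminus Z(u)$;
\item $\chi:\B_1\to\{0,1\}$ is measurable and $\chi=1$ outside $Z(u)$;
\item for every admissible $Y$,
$$\int_{B_1}\big(|\nabla u|^2\dv Y-2\nabla u\cdot DY\,\nabla u\big)\,dX+\frac\pi2\int_{\B_1}\chi\,\dv_xY\,dx=0.$$
\end{enumerate}
We call $u$ a \emph{critical point} if this holds with $\chi=\chi_{\{u(\cdot,0)>0\}}$.
\end{defn}

Condition (3) says that the first variation of the energy under deformations of the domain vanishes. The function $\chi$ is allowed to differ from $\chi_{\{u>0\}}$ so that the class is closed under limits. For example, the solutions \eqref{slab} converge to the pair $(0,1)$.

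A point of $F(u)$ is \emph{regular} if near it $F(u)$ is a $C^\infty$ hypersurface of $\R^n$, $u(\cdot,0)$ is positive on exactly one side, and at each point $x_0$ of this hypersurface
\begin{equation}\label{fbc}
u(x_0+t\nu,0)=\sqrt t+o(\sqrt t)\qquad\mbox{as }t\to0^+,
\end{equation}
where $\nu$ is the unit normal pointing to that side. The remaining points form the \emph{singular set} $\Sigma(u)$, which is relatively closed in $\B_1$. Our main result is the following.

\begin{thm}\label{main}
Let $(u,\chi)$ be a variational solution in $B_1\subset\R^{n+1}$. Then $\Sigma(u)$ has Hausdorff dimension at most $n-2$. If $n=2$, it is at most countable.
\end{thm}

The dimension $n-2$ is attained, see Remark \ref{sharp}. As a first consequence, the function $\chi$ carries no extra information, except in a trivial case.

\begin{thm}\label{chi}
Let $(u,\chi)$ be a variational solution in $B_1$ with $u(\cdot,0)\not\equiv0$. Then $\chi=\chi_{\{u(\cdot,0)>0\}}$ a.e. In particular, suppose that critical points $u_k$ are bounded in $C^{0,1/2}_{loc}(B_1)$ and converge to $u$. Then either $u$ vanishes on $\B_1$, or $u$ is a critical point and $E(u_k,B_r)\to E(u,B_r)$ for all $r<1$.
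\end{thm}

A second consequence concerns the boundary reaction problem
\begin{equation}\label{Peps}
\Delta u_\eps=0\quad\mbox{in }B_1\cap\{y>0\},\qquad \p_yu_\eps=\frac1\eps\,\beta\Big(\frac{u_\eps}\eps\Big)\quad\mbox{on }\B_1,
\end{equation}
studied in \cite{PSS} and, for traveling waves, in \cite{CMS}. Here $\beta$ is Lipschitz, positive in $(0,1)$, zero elsewhere, and normalized by $\int\beta=\pi/8$. We extend solutions evenly in $y$.

\begin{thm}\label{reaction}
Let $u_\eps\ge0$ be uniformly bounded solutions of \eqref{Peps}, and let $u$ be any of their limits as $\eps\to0$. Then $F(u)$ is smooth, and \eqref{fbc} holds, outside a relatively closed set of dimension at most $n-2$.
\end{thm}

We now describe the proof of Theorem \ref{main}. Points with a nonzero blow-up are treated in the usual way, with the monotonicity formula of Weiss and the flatness theorem of \cite{DR}. The difficulty lies in the \emph{degenerate} points, where the blow-up is $(0,1)$. At these points we use the frequency formula of V\u arv\u aruc\u a and Weiss \cite{VW}, which is also the basic tool in \cite{KW}. Two new steps are needed.

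First, the normalized rescalings of $u$ need not converge strongly. A finely divided zero set may produce a Robin condition in the limit, as in the homogenization of perforated domains \cite{CM}. We show that this does not happen for blow-ups with $n-1$ symmetries. It follows that, outside a set of dimension $n-2$, every degenerate point has frequency $1$ and normalized blow-up a multiple of $|y|$.

Second, $|y|$ is invariant in all $n$ directions, so dimension reduction gives no information on the remaining points. We prove that they do not exist. At such a point a Monneau type formula \cite{M} shows that the average of $u$ on $\B_r$ decays like $r^{11/4}$ or faster. On the other hand, stationarity gives a doubling inequality for the measure $(2u+\frac\pi2(1-\chi))\,dx$ whenever $u$ is close to $|y|$. The two rates are incompatible unless the measure vanishes near the point.

We do not decide whether degenerate points occur at all, nor whether $\mathcal H^{n-1}(F(u))$ is always locally finite. Our results do not improve the known dimension bound for minimizers.

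Section 2 contains the compactness of variational solutions and the regularity of flat points. Degenerate points are studied in Section 3, and those of frequency one are excluded in Section 4. The three theorems are proved in Section 5.

\section{Compactness, monotonicity and flat points}

{\bf Notation.} We identify $x\in\R^n$ with $(x,0)$, and write $\B_r(x_0)=B_r(x_0)\cap\{y=0\}$ and $B_r^+=B_r\cap\{y>0\}$. We set
$$T(v,w)[Y]:=\int\big(\nabla v\cdot\nabla w\,\dv Y-\nabla v\cdot DY\nabla w-\nabla w\cdot DY\nabla v\big)\,dX$$
and $T(v):=T(v,v)$. Where $v$ and $w$ are harmonic, the integrand is the divergence of
\begin{equation}\label{rellich}
(\nabla v\cdot\nabla w)\,Y-(Y\cdot\nabla v)\nabla w-(Y\cdot\nabla w)\nabla v.
\end{equation}
With $\zeta:=\frac\pi2(1-\chi)$, condition (3) of Definition \ref{def} reads
\begin{equation}\label{inner}
T(u)[Y]=\int\zeta\,\dv_xY\,dx\qquad\mbox{for all admissible }Y.
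\end{equation}

\subsection{Preliminary remarks}
We may assume that $u$ is even in $y$. Indeed, write $u=u_e+u_o$ as the sum of its even and odd parts. By reflection $u_o$ is harmonic in $B_1$, so $T(u_o)=0$. If $Y$ is symmetric under $y\mapsto-y$, then $T(u_e,u_o)[Y]=0$, and \eqref{inner} holds for $u_e$. If $Y$ is antisymmetric, both sides of \eqref{inner} vanish for $u_e$. Hence $(u_e,\chi)$ is a variational solution with the same trace as $u$. From now on all solutions are even.

It is convenient to have a class that is invariant under multiplication by constants. We call $(u,\zeta)$ a \emph{stationary pair} if $u\ge0$ is even, continuous, in $H^1_{loc}$ and harmonic outside $Z(u)$, the function $\zeta\ge0$ is bounded, and \eqref{inner} holds. This class is preserved by
\begin{equation}\label{scaling}
(u,\zeta)\longmapsto\big(\lambda\,u(x_0+rX),\ \lambda^2r\,\zeta(x_0+rx)\big),\qquad\lambda,r>0.
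\end{equation}
The choice $\lambda=r^{-1/2}$ preserves variational solutions.

If $(u,\zeta)$ is a stationary pair then $u$ is subharmonic. Moreover
\begin{equation}\label{outer}
\int\nabla u\cdot\nabla w\,dX=0\qquad\mbox{if }w\in H^1\cap C_c\mbox{ vanishes on }Z(u),
\end{equation}
as one sees by testing with $(\pm w-\eps)^+$. In particular
\begin{equation}\label{square}
\int\varphi|\nabla u|^2\,dX=\frac12\int u^2\Delta\varphi\,dX\qquad\mbox{for }\varphi\in C_c^\infty.
\end{equation}
These two identities do not use \eqref{inner}.

\begin{lem}[Compactness]\label{compact}
Let $(u_k,\chi_k)$ be variational solutions with $u_k$ bounded in $C^{0,1/2}_{loc}$. Along a subsequence, $u_k\to u$ locally uniformly and in $H^1_{loc}$, $\chi_k\to\chi$ in $L^1_{loc}$, and $(u,\chi)$ is a variational solution.
\end{lem}

\begin{proof}
By \eqref{square}, a subsequence converges locally uniformly and weakly in $H^1_{loc}$. The limit is harmonic outside $Z(u)$, so it satisfies \eqref{square} too. Hence the convergence is strong in $H^1_{loc}$.

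For $\chi_k$ we argue as in Allard's constancy lemma \cite{Al}. Taking $Y=\psi(y)(\xi(x),0)$ in \eqref{inner}, with $\psi(0)=1$, we find locally
$$\nabla\chi_k=\dv G_k+g_k.$$
Here $G_k$ and $g_k$ are integrals in $y$ of quadratic expressions in $\nabla u_k$, so they converge in $L^1$. If $\varphi(x)$ is a cutoff function, then
$$\varphi\chi_k=\Delta^{-1}\dv\dv(\varphi G_k)+\Delta^{-1}\dv\tilde g_k,$$
where the $\tilde g_k$ are bounded in $L^1$ and supported in a fixed compact set. The last term is a convolution with a locally integrable kernel, so it is precompact in $L^1_{loc}$. The first term converges in measure, by the weak $(1,1)$ Calder\'on--Zygmund estimate applied to mollifications of $\varphi(G_k-G_l)$. As $0\le\chi_k\le1$, a subsequence converges in $L^1_{loc}$. All conditions in Definition \ref{def} now pass to the limit.
\end{proof}

\subsection{The density}
For a stationary pair and a center $x_0\in\R^n$ we set
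$$D(r):=\int_{B_r(x_0)}|\nabla u|^2,\qquad A(r):=\int_{\B_r(x_0)}\zeta,\qquad H(r):=\int_{\p B_r(x_0)}u^2.$$
We use \eqref{outer} with $w$ a radial multiple of $u$, and \eqref{inner} with radial vector fields. Denoting by $u_\nu$ the radial derivative, we obtain for a.e. $r$
\begin{equation}\label{ids}
\begin{gathered}
D=\int_{\p B_r}uu_\nu,\qquad H'=\frac nrH+2D,\\
r(D-A)'=(n-1)D-nA+2r\int_{\p B_r}u_\nu^2.
\end{gathered}
\end{equation}
For a variational solution define
$$\Theta(x_0,r):=1+\frac{2}{\pi|\B_1|}\left(\frac{D-A}{r^n}-\frac{H}{2r^{n+1}}\right).$$
Then \eqref{ids} gives the monotonicity formula of Weiss \cite{W}, in the form found in \cite{A,DS1} for the thin problem:
\begin{equation}\label{weiss}
\p_r\Theta(x_0,r)=\frac{4}{\pi|\B_1|}\,r^{-n}\int_{\p B_r(x_0)}\Big(u_\nu-\frac u{2r}\Big)^2.
\end{equation}
For fixed $r$, the quantity $\Theta(x_0,r)$ is continuous in $x_0$, and also under the convergence of Lemma \ref{compact}. So $\Theta(x_0):=\Theta(x_0,0^+)$ is upper semicontinuous, jointly in the point and in the solution.

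Let $x_0\in Z(u)$. The rescalings $(r^{-1/2}u(x_0+rX),\chi(x_0+rx))$ subconverge as $r\to0$ to global variational solutions $(u_0,\chi_0)$, which we call \emph{blow-ups}. By \eqref{weiss}, $u_0$ is homogeneous of degree $1/2$. Thus $D=H/(2r)$ for $u_0$, and
\begin{equation}\label{density}
\Theta(x_0)=\fint_{\B_1}\chi_0\,dx\in[0,1].
\end{equation}

\begin{lem}\label{half}
We have $\Theta\ge1/2$ on $F(u)$.
\end{lem}

\begin{proof}
If $x_0\in F(u)$ lies on the boundary of a ball of $\R^n$ contained in $\{u>0\}$, this follows from \eqref{density}. Such points are dense in $F(u)$, and $\Theta$ is upper semicontinuous.
\end{proof}

\subsection{Flat points}
Integrating the divergence of \eqref{rellich} outside a thin tube around $L:=\{x_n=y=0\}$, we find
\begin{equation}\label{TU}
T(U)[Y]=\frac\pi2\int_LY\cdot e_n\,d\mathcal H^{n-1}\qquad\mbox{for admissible }Y.
\end{equation}

\begin{lem}\label{cones}
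Let $(u_0,\chi_0)$ be a global variational solution with $u_0$ homogeneous of degree $1/2$. Assume that $Z(u_0)$ contains, or is contained in, $Z(U)$. Then either $u_0\equiv0$ and $\chi_0$ is constant, or $(u_0,\chi_0)=(U,\chi_{\{x_n>0\}})$.
\end{lem}

\begin{proof}
Suppose $u_0\not\equiv0$. Label the functions $u_0$, $U$ as $w_1$, $w_2$ so that $Z(w_1)\subset Z(w_2)$. The open set $G=\p B_1\setminus Z(w_1)$ is connected, and $w_1$ is a positive Dirichlet eigenfunction in $G$, hence the first one. The function $w_2$ belongs to $H^1_0(G)$ and has the same Rayleigh quotient. So the two are proportional.

In all cases $u_0=aU$ with $a\ge0$. By \eqref{inner} and \eqref{TU}, $\chi_0$ is constant on each side of $\{x_n=0\}$ and jumps by $a^2$. Hence $a\in\{0,1\}$, and the lemma follows.
\end{proof}

We recall the flatness theorem. A viscosity solution is a continuous even function $u\ge0$, harmonic outside $Z(u)$, which cannot be touched at a point of $F(u)$ from below (above) by a strict comparison subsolution (supersolution) whose $C^2$ free boundary passes through that point. See \cite{DR}.

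\begin{thm}[\cite{DR,DS2,DS3}]\label{flat}
There is $\bar\eps=\bar\eps(n)>0$ such that if $u$ is a viscosity solution in $B_1$ and
$$\B_1\cap\{x_n\le-\bar\eps\}\subset Z(u)\subset\{x_n\le\bar\eps\},$$
then all points of $F(u)\cap\B_{1/2}$ are regular.
\end{thm}

\begin{prop}\label{reg}
If $(U,\chi_{\{x_n>0\}})$ is a blow-up of a variational solution at $x_0\in F(u)$, then $x_0$ is regular.
\end{prop}

\begin{proof}
Let $(u_k,\chi_k)$ be the corresponding rescalings. For the limit, monotonicity gives $\Theta(x,r)\le\Theta(x,\infty)=1/2$ for all $x$ and $r$. Also $\Theta(x)=0$ when $x_n<0$. By upper semicontinuity and Lemma \ref{half}, for $k$ large
\begin{equation}\label{pinch}
\tfrac12\le\Theta\le\tfrac34\qquad\mbox{on }F(u_k)\cap\B_1,
\end{equation}
and $F(u_k)$ does not meet $\B_1\cap\{x_n\le-\bar\eps\}$. Since $\chi_k\to0$ in $L^1$ on this connected set, $u_k$ vanishes on it. By uniform convergence, $u_k>0$ on $\B_1\cap\{x_n\ge\bar\eps\}$.

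It remains to check that $u_k$ is a viscosity solution. Suppose that a comparison function $v$ touches $u_k$ at $x_1\in F(u_k)\cap F(v)$, and let $\nu$ be the normal to $F(v)$ there. Then there is a ball of $\R^n$, tangent to $F(v)$ at $x_1$, on which $u_k$ is positive or on which it vanishes.

By \eqref{density}, \eqref{pinch} and Lemma \ref{cones}, no blow-up of $u_k$ at $x_1$ is zero. If $u_k$ vanishes on the ball, the zero set of every blow-up contains $\{x\cdot\nu\le0\}$. If $u_k$ is positive on the ball, the zero set of every blow-up is contained in $\{x\cdot\nu\le0\}$, by the strong maximum principle. Lemma \ref{cones} gives
$$u_k(x_1+X)=U(x\cdot\nu,y)+o(|X|^{1/2}),$$
where $U$ is viewed as a function of two variables. Hence the coefficient of $v$ at $x_1$ is exactly $1$, and $|u_k-v|=o(|X-x_1|^{1/2})$. Near $x_1$, the function $|u_k-v|$ is nonnegative and superharmonic in $\{v>0\}$. By the Hopf lemma for slit domains it vanishes identically. So $v$ is not strict, and Theorem \ref{flat} applies.
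\end{proof}

\section{Degenerate points}

Let $(u,\chi)$ be a variational solution, and let
$$\mathcal D:=\{x\in F(u):\ \Theta(x)=1\}$$
be its set of \emph{degenerate points}. At a free boundary point $H(r)>0$ for all $r$, by subharmonicity.

\subsection{The frequency}
Following \cite{VW,KW}, we define
$$N(x_0,r):=\frac{r(D-A)}H,\qquad V(x_0,r):=\frac{rA}H\ge0,$$
$$S(x_0,r):=\frac1H\int_{\p B_r(x_0)}\big(ru_\nu-(N+V)u\big)^2.$$

\begin{lem}\label{freq}
If $x_0\in\mathcal D$, then $N(x_0,r)\ge1/2$ and
\begin{equation}\label{Nprime}
r\,\p_rN\ge2S+2V^2,\qquad r\,\p_r\log(r^{-n}H)=2(N+V).
\end{equation}
\end{lem}

\begin{proof}
The inequality $\Theta(x_0,r)\ge1$ is the same as $N\ge1/2$. By \eqref{ids} we have $rH'/H=n+2(N+V)$, which is the second formula, and
$$\frac{r^2}H\int_{\p B_r}u_\nu^2=S+(N+V)^2.$$
Therefore
\begin{align*}
rN'&=N+\big[(n-1)N-V+2S+2(N+V)^2\big]-N\big[n+2(N+V)\big]\\
&=2S+2V^2+V(2N-1).\qedhere
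\end{align*}
\end{proof}

We write $N(x_0):=N(x_0,0^+)$ for $x_0\in\mathcal D$.

\begin{lem}\label{blow}
Let $0\in\mathcal D$, $N_0:=N(0)$ and $r_k\to0$. Let $(v_k,\zeta_k)$ be the rescalings \eqref{scaling} about $0$ with $r=r_k$, normalized by $\int_{\p B_1}v_k^2=1$. Along a subsequence, $v_k\to v$ weakly in $H^1_{loc}(\R^{n+1})$, and
\begin{equation}\label{strong}
\zeta_k\to0\ \mbox{ in }L^1_{loc},\qquad X\cdot\nabla v_k-N_0v_k\to0\ \mbox{ in }L^2_{loc}.
\end{equation}
The limit $v$ is even, nonnegative, not identically zero, harmonic in $\{y\ne0\}$ and homogeneous of degree $N_0$.

If moreover $x_k\in\mathcal D$, $x_k/r_k\to\xi$ and $N(x_k)\to N_0$, then $\xi\cdot\nabla v_k\to0$ in $L^2_{loc}$.
\end{lem}

\begin{proof}
We use a subscript $k$ for the quantities associated with $(v_k,\zeta_k)$ and the center $0$. On any compact interval $I\subset(0,\infty)$, Lemma \ref{freq} gives
\begin{equation}\label{small}
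N_k\to N_0\ \mbox{ uniformly},\qquad\int_I(S_k+V_k^2)\,dr\to0.
\end{equation}
Hence $H_k(r)\to r^{n+2N_0}$ uniformly on $I$. The functions
$$D_k=(N_k+V_k)H_k/r,\qquad A_k=V_kH_k/r$$
are nondecreasing in $r$. So $D_k(r)$ is bounded and $A_k(r)\to0$ for each $r$. This gives the weak convergence of $v_k$ and the first statement in \eqref{strong}. By compactness of the trace, $v\not\equiv0$. Next,
$$\int_{\{|X|\in I\}}(X\cdot\nabla v_k-N_0v_k)^2=\int_IH_k\big(S_k+(N_k+V_k-N_0)^2\big)\,dr\to0.$$
The integral over a small ball around $0$ is uniformly small, by the $H^1$ bound. This proves \eqref{strong}, and the homogeneity of $v$ follows.

For the last statement, fix $R$ and a small $\rho$. For $k$ large and $r\le Rr_k$,
$$N(x_k)\le N(x_k,r)\le N(x_k,\rho),$$
and $N(x_k,\rho)\to N(0,\rho)$. Letting $\rho\to0$, we see that \eqref{small} also holds for the centers $x_k/r_k$. The corresponding $H_k$ are bounded, so as before
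$$(X-x_k/r_k)\cdot\nabla v_k-N_0v_k\to0\qquad\mbox{in }L^2_{loc}.$$
We conclude by subtracting \eqref{strong}.
\end{proof}

\subsection{Blow-ups with $n-1$ symmetries}
In general we do not know that $v\Delta v=0$, or that $v$ is stationary, since energy may concentrate on $\{y=0\}$. The next lemma rules this out in the case we need. Defect measures are used here in the spirit of \cite{L}.

\begin{lem}\label{oneD}
In the setting of Lemma \ref{blow}, assume that $\xi\cdot\nabla v_k\to0$ in $L^2_{loc}$ for $n-1$ linearly independent vectors $\xi\in\R^n$. Then $N_0=1$.
\end{lem}

\begin{proof}
After a rotation, $\p_iv_k\to0$ in $L^2_{loc}$ for $i<n$. Passing to a subsequence,
$$(\p_nv_k)^2\rightharpoonup(\p_nv)^2+\mu_1,\qquad(\p_yv_k)^2\rightharpoonup(\p_yv)^2+\mu_2$$
as measures, with $\mu_1,\mu_2\ge0$. The convergence $v_k\to v$ is smooth in $\{y\ne0\}$, so $\mu_1$ and $\mu_2$ are supported in $\{y=0\}$. For the same reason $y\,\p_yv_k$ converges strongly in $L^2_{loc}$. By \eqref{strong}, so does $x_n\p_nv_k$. Hence $\mu_1$ is supported in $L=\{x_n=y=0\}$.

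We now take $Y=y\,\psi(y/\eps)\varphi(x)\,e_{n+1}$ in \eqref{inner}, where $\psi$ is a cutoff function with $\psi(0)=1$. The right-hand side vanishes. Letting $k\to\infty$ and then $\eps\to0$, we get $\int\varphi\,d(\mu_1-\mu_2)=0$. So $\mu:=\mu_1+\mu_2=2\mu_1$ is supported in $L$.

In polar coordinates $x_n+iy=\rho e^{i\theta}$, $0\le\theta\le\pi$, we have
$$v=\rho^{N_0}\big(\alpha\cos N_0\theta+\alpha'\sin N_0\theta\big).$$
Since $N_0>0$, the distribution $\Delta v^2$ has no mass on $L$, and
$$\tfrac12\Delta v^2=|\nabla v|^2+2\,v(x,0)\,\p_yv(x,0^+)\,\mathcal H^n\llcorner\{y=0\}.$$
On the other hand, \eqref{square} for $v_k$ gives $\frac12\Delta v^2=|\nabla v|^2+\mu$. Thus $\mu$ is absolutely continuous with respect to $\mathcal H^n$, and it is supported in $L$. We conclude that
$$\mu=0,\qquad v\,\p_yv=0\quad\mbox{on }\{y=0\}\setminus L.$$

So the angular part of $v$ is a nonnegative eigenfunction on $(0,\pi)$, with a Dirichlet or a Neumann condition at each end. Two Neumann conditions give $N_0=0$, which is excluded. Mixed conditions give $v=aU$ with $a>0$, up to a reflection. But $\mu=0$ means that $v_k\to v$ strongly in $H^1_{loc}$. As $\zeta_k\to0$, we get $T(v)[Y]=0$ for all admissible $Y$, contradicting \eqref{TU}. Hence both conditions are Dirichlet, and $N_0=1$.
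\end{proof}

\section{Points of frequency one}

This section is devoted to the following result.

\begin{prop}\label{notone}
There is no point $x_0\in\mathcal D$ with $N(x_0)=1$.
\end{prop}

For a stationary pair we write $f:=u(\cdot,0)$ and
$$m(r)=m(u,r):=\int_{\B_r}(2f+\zeta)\,dx.$$
We will bound $m$ from above and from below. Constants denoted by $C$ depend only on $n$, unless otherwise stated.

\subsection{A decomposition}
Suppose that $0\le u\le C$ in $B_\rho$, with $\rho\le2$. Let $h$ be the even Poisson extension of $f\chi_{\B_\rho}$, and write
\begin{equation}\label{split}
u=p+h\qquad\mbox{in }B_\rho.
\end{equation}
Then $p$ is even, harmonic in $B_\rho^+$, and zero on $\B_\rho$. Its odd extension from $B_\rho^+$ is harmonic in $B_\rho$. In particular
$$a(x):=\p_yp(x,0^+)$$
is smooth in $\B_\rho$, and $h\in H^1_{loc}(B_\rho)$. For each $y$ we have
$$\|h(\cdot,y)\|_{L^1}\le m(\rho),\qquad\|h(\cdot,y)\|_{L^\infty}\le C\min\{1,\ m(\rho)|y|^{-n}\}.$$
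Multiplying these and integrating in $y$, we obtain the superlinear bound
\begin{equation}\label{super}
\int h^2\,dX\le C\,m(\rho)^{1+\frac1n}.
\end{equation}

\subsection{The upper bound}
The proof of the next lemma is based on a monotonicity formula of Monneau type, compare \cite{M,GP}.

\begin{lem}\label{upper}
Assume that $0\in\mathcal D$ and $N(0)=1$. Multiply $u$ by a suitable positive constant, and $\zeta$ by its square. Then $u_r(X):=u(rX)/r$ converges to $|y|$ in $L^2_{loc}$ as $r\to0$, and
$$m(u,r)=O\big(r^{n+\frac{11}4}\big).$$
\end{lem}

\begin{proof}
Green's identity, together with $|y|\Delta u=0$ and $\Delta|y|=2\mathcal H^n\llcorner\{y=0\}$, gives
\begin{equation}\label{green}
\int_{\p B_r}|y|\Big(u_\nu-\frac ur\Big)=-2\int_{\B_r}f.
\end{equation}
For $b\ge0$ let
$$M_b(r):=r^{-n-2}\int_{\p B_r}(u-b|y|)^2.$$
Since $N(0,r)\ge1$, we have $D-H/r\ge A$. Thus \eqref{ids} and \eqref{green} imply
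\begin{equation}\label{monneau}
M_b'(r)=2r^{-n-2}\Big(D-\frac Hr+2b\int_{\B_r}f\Big)\ge2r^{-n-2}\int_{\B_r}(\zeta+2bf).
\end{equation}
In particular $M_0(0^+)$ exists and is finite. It is positive, because $r^{-n-2}\int_{\p B_r}u|y|$ is positive and, by \eqref{green}, nonincreasing in $r$.

Any limit $v$ in Lemma \ref{blow} is homogeneous of degree $1$ and satisfies \eqref{green}. So it vanishes on $\{y=0\}$, and it is the multiple of $|y|$ fixed by the normalization. Therefore $u_r$ converges to a positive multiple of $|y|$, which we normalize to be $|y|$. By subharmonicity, $u_r\le C$ in $B_1$ for $r$ small.

The pair $(u_r,\zeta(rx)/r)$ is stationary and satisfies \eqref{monneau}. Moreover
\begin{equation}\label{mscale}
m(u_r,\rho)=r^{-n-1}m(u,r\rho).
\end{equation}
Let
$$\omega(r):=\min_{b\in\R}\|u_r-b|y|\|_{L^2(B_1)}.$$
Then $\omega(r)\to0$, and the optimal $b$ tends to $1$. We integrate \eqref{monneau} for $u_r$ and this $b$ over $(1/2,3/4)$. Using also the monotonicity of $M_b$ on $(3/4,1)$, we find
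\begin{equation}\label{quad}
m(u_r,1/2)\le CM_b(3/4)\le C\omega(r)^2.
\end{equation}
Now write $u_r=p+h$ in $B_{1/2}$ as in \eqref{split}. By \eqref{super} and \eqref{quad},
$$\|h\|_{L^2}\le C\omega(r)^{1+\frac1n},\qquad\|p-b|y|\|_{L^2(B_{1/2})}\le C\omega(r).$$
Interior estimates for the odd extension of $p-b|y|$ give
$$\big|p-a(0)|y|\big|\le C\omega(r)\,\theta^2\qquad\mbox{in }B_\theta,\quad\theta\le1/4.$$
Hence
$$\omega(\theta r)\le C\theta\,\omega(r)+C\theta^{-\frac{n+3}2}\omega(r)^{1+\frac1n}.$$
We fix $\theta$ small, and obtain $\omega(\theta r)\le\theta^{7/8}\omega(r)$ for all small $r$. Thus $\omega(r)=O(r^{7/8})$. The bound for $m$ follows from \eqref{mscale} and \eqref{quad}.
\end{proof}

\subsection{The lower bound}
We now remove the smooth part $p$ from the stationarity condition. What remains is an inequality that is linear in $f$ and $\zeta$, up to an error controlled by \eqref{super}.

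\begin{lem}\label{key}
Let $(u,\zeta)$ be a stationary pair, decomposed in $B_\rho$ as in \eqref{split}. Let $\eta=\eta(r)$, $r=|X|$, be smooth, nonincreasing, constant near $0$ and compactly supported in $B_\rho$. Set $\varphi:=(n-1)\eta+r\eta'$. Then
\begin{equation}\label{keyineq}
\begin{split}
\int_{\B_\rho}\Big[2af\big(-r\eta'-(n+1)\eta\big)+\zeta\big(-r\eta'-n\eta\big)&-4f\eta\,x\cdot\nabla a\Big]dx\\
&\le-\frac12\int_{B_\rho}h^2\Delta\varphi\,dX.
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Take $Y=\eta X$, and integrate the divergence of \eqref{rellich} over $\{|y|>\tau\}$. On $\{|y|=\tau\}$, both $Y\cdot e_{n+1}$ and $Y\cdot\nabla p$ are $O(\tau)$. Also $\tau\int_{\{y=\tau\}}|\nabla h|\to0$ on the support of $Y$, along a sequence $\tau\to0$.

It follows that $T(p)[Y]=0$. In $T(p,h)[Y]$ the only boundary term that survives is
$$2\int_{\{y=\tau\}}\p_yp\ \eta\,x\cdot\nabla_xh\,dx=-2\int_{\{y=\tau\}}h\,\dv_x(\p_yp\ \eta\,x)\,dx\ \longrightarrow\ -2\int f\dv_x(a\eta x)\,dx.$$
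Hence \eqref{inner} becomes
\begin{equation}\label{k1}
T(h)[Y]=\int\big[(4af+\zeta)(n\eta+r\eta')+4f\eta\,x\cdot\nabla a\big]\,dx.
\end{equation}
Since $\eta'\le0$,
\begin{equation}\label{k2}
T(h)[Y]=\int\big(\varphi|\nabla h|^2-2r\eta'h_\nu^2\big)\,dX\ge\int\varphi|\nabla h|^2\,dX.
\end{equation}
Finally, $\varphi h$ vanishes on $Z(u)$, so it can be used in \eqref{outer}. As $\Delta p=2a\,\mathcal H^n\llcorner\{y=0\}$, we get
\begin{equation}\label{k3}
\int\varphi|\nabla h|^2\,dX=2\int a\varphi f\,dx+\frac12\int h^2\Delta\varphi\,dX.
\end{equation}
Combining \eqref{k1}, \eqref{k2} and \eqref{k3} gives \eqref{keyineq}.
\end{proof}

The error in \eqref{keyineq} involves the mass of a larger ball. A single use of the inequality therefore does not exclude that $m$ vanishes to infinite order. We absorb the error by an iteration of De Giorgi type.

\begin{lem}[Doubling]\label{doubling}
There is $C_0=C_0(n)$ with the following property. For each $\theta\in(0,1/4)$ there is $\eps=\eps(\theta,n)>0$ such that, if $(u,\zeta)$ is a stationary pair in $B_2$ with
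$$\|u-|y|\|_{L^2(B_2)}\le\eps,\qquad m(3/2)\le\eps,$$
then
$$m(1/2)\le C_0\,\theta^{-n-2}\,m(\theta).$$
\end{lem}

\begin{proof}
By subharmonicity, $u\le C$ in $B_{3/2}$. For $j\ge0$ let
$$\rho_j:=\tfrac12+2^{-j},\qquad\sigma_j:=\tfrac12(\rho_j+\rho_{j+1}),\qquad m_j:=m(\rho_j).$$
Let $p_j$, $h_j$, $a_j$ be given by \eqref{split} in $B_{\rho_j}$. Let $\Gamma\ge8^n$ be a constant, depending only on $n$, to be fixed below. We say that $j$ is \emph{good} if
$$m_i\le\eps\,\Gamma^{-i}\qquad\mbox{for all }i\le j.$$
By hypothesis $0$ is good.

{\it Step 1.} We claim that if $j$ is good, then
\begin{equation}\label{aj}
|a_j-1|+|\nabla a_j|\le\tfrac1{20}\qquad\mbox{in }\B_{\sigma_j}.
\end{equation}
For $1\le i\le j$ we have $p_i-p_{i-1}=h_{i-1}-h_i$ in $B_{\rho_i}$. By \eqref{super}, the $L^2$ norm of this function is at most $Cm_{i-1}^{1/2}$. Likewise $\|p_0-|y|\|_{L^2(B_{\rho_0})}\le C\eps^{1/2}$. Interior estimates for the odd extensions give
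$$\|a_j-1\|_{C^1(\B_{\sigma_j})}\le C\eps^{1/2}+C\sum_{i=1}^j2^{(n+3)i}\,m_{i-1}^{1/2}.$$
We fix $\Gamma:=\max\{8^n,4^{n+4}\}$. Then the right-hand side is at most $C\eps^{1/2}$, and \eqref{aj} holds for $\eps$ small.

{\it Step 2.} We claim that if $j$ is good, then
\begin{equation}\label{rec}
m_{j+1}\le K+\tfrac12\,\eps\,\Gamma^{-j-1},\qquad K:=C_1\theta^{-n-2}m(\theta),
\end{equation}
with $C_1=C_1(n)$. We apply Lemma \ref{key} in $B_{\rho_j}$ with $\eta=\eta_0\psi$. Here $\eta_0$ is smooth and nonincreasing, constant near $0$, equal to $r^{-n-2}$ for $r\ge\theta$, and satisfies
$$\eta_0+r|\eta_0'|\le C\theta^{-n-2}.$$
The function $\psi$ is a standard nonincreasing cutoff, equal to $1$ for $r\le\rho_{j+1}$ and to $0$ for $r\ge\sigma_j$.

For $r\ge\theta$ we have $-r\eta'\ge(n+2)\eta$. By \eqref{aj} and $|x|\le5/4$, the integrand on the left of \eqref{keyineq} is then at least
$$\big(2a_j-4|x||\nabla a_j|\big)f\eta+2\zeta\eta\ \ge\ \tfrac12(2f+\zeta)\,\eta.$$
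For $r<\theta$ it is at least $-C\theta^{-n-2}(2f+\zeta)$. Moreover $\eta\ge1$ for $r\le\rho_{j+1}$, and $|\Delta\varphi|\le C(\theta)\,8^j$. Using \eqref{super}, we conclude that
$$m_{j+1}\le C_1\theta^{-n-2}m(\theta)+C(\theta)\,8^j\,m_j^{1+\frac1n}.$$
Since $j$ is good and $\Gamma^{1/n}\ge8$, the last term is at most $C(\theta)\,\eps^{1+1/n}\,\Gamma^{-j}$. This gives \eqref{rec} if $\eps$ is small depending on $\theta$ and $n$.

{\it Step 3.} If all $j$ are good, then $m(1/2)=0$. Otherwise let $j$ be the last good index. Then $\eps\Gamma^{-j-1}<m_{j+1}$, and \eqref{rec} gives $m_{j+1}\le K+\frac12m_{j+1}$. Thus $m(1/2)\le m_{j+1}\le2K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{notone}]
Assume that $0\in\mathcal D$ and $N(0)=1$, and normalize $u$ as in Lemma \ref{upper}. Fix $\theta$ so small that
$$C_0^{-1}\theta^{n+2}\ge(2\theta)^{n+\frac52}.$$
By Lemma \ref{upper} and \eqref{mscale}, the rescalings $u_r$ satisfy the hypotheses of Lemma \ref{doubling} for all small $r$. Hence there is $r_0>0$ such that
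$$m(u,2\theta r)\ge(2\theta)^{n+\frac52}\,m(u,r)\qquad\mbox{for all }r\le r_0.$$
Iterating, we find $m(u,r)\ge(r/r_0)^{n+5/2}\,m(u,r_0)$ for $r=(2\theta)^kr_0$. On the other hand $m(u,r)=O(r^{n+11/4})$. Therefore $m(u,r_0)=0$. So $u$ vanishes on $\B_{r_0}$, which contradicts $0\in F(u)$.
\end{proof}

\section{Partial regularity of the free boundary}

We use the following form of the dimension reduction argument, which is a restatement of a result in \cite[Section 7]{FRS}. We include the short proof.

\begin{lem}\label{gmt}
Let $G\subset\R^n$ and $g:G\to\R$. There is a set $G'\subset G$ of Hausdorff dimension at most $n-2$, and at most countable if $n=2$, with the following property. For each $x\in G\setminus G'$ there are radii $r_k\to0$ and points $x_k^1,\dots,x_k^{n-1}\in G$ such that
$$g(x_k^i)\to g(x),\qquad\frac{x_k^i-x}{r_k}\to\xi^i,$$
where $\xi^1,\dots,\xi^{n-1}$ are linearly independent.
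\end{lem}

\begin{proof}
Let $G'$ be the set of points of $G$ where the property fails, and let $\eps>0$. For each $x\in G'$ there is an integer $j$ such that, for all $r<1/j$, the set
$$\{x'\in G\cap\B_r(x):\ |g(x')-g(x)|<1/j\}$$
lies within distance $\eps r$ of an $(n-2)$-plane through $x$. Split $G'$ into countably many pieces on which $j$ is constant and $g$ oscillates by less than $1/j$. In any ball of radius $r<1/j$ centered on a piece, that piece is covered by $C\eps^{2-n}$ balls of radius $\eps r$ centered on it. Iterating, its dimension is at most $n-2+C/|\log\eps|$. Now let $\eps\to0$.

If $n=2$, then $(x,g(x))$ is an isolated point of the graph of $g$ for every $x\in G'$. So $G'$ is at most countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first apply Lemma \ref{gmt} with $G=\mathcal D$ and $g=N$. At a point of $G\setminus G'$, Lemmas \ref{blow} and \ref{oneD} give $N=1$. This is impossible by Proposition \ref{notone}. Hence $\mathcal D=G'$.

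Next we apply Lemma \ref{gmt} with $G=\Sigma(u)\setminus\mathcal D$ and $g=\Theta$. Suppose that $x\in G\setminus G'$, and let $(u_0,\chi_0)$ be a blow-up at $x$ along a subsequence of the radii $r_k$. For fixed $R$, small $\rho$ and large $k$,
$$\Theta(x_k^i)\le\Theta(x_k^i,Rr_k)\le\Theta(x_k^i,\rho),$$
and the right-hand side tends to $\Theta(x,\rho)$. Letting $\rho\to0$, we get $\Theta(x_k^i,Rr_k)\to\Theta(x)$ for every $R$. By \eqref{weiss}, $u_0$ is homogeneous of degree $1/2$ about each $\xi^i$, as well as about $0$. So $\xi^i\cdot\nabla u_0=0$ for all $i$.

After a rotation $u_0$ depends only on $(x_n,y)$, and $Z(u_0)$ is a hyperplane of $\R^n$, a half-space, or $\R^n$. We may thus assume that Lemma \ref{cones} applies. Since $1/2\le\Theta(x)<1$, \eqref{density} shows that $\chi_0$ is not constant. Hence $(u_0,\chi_0)=(U,\chi_{\{x_n>0\}})$, and $x$ is regular by Proposition \ref{reg}. This is a contradiction, so $G=G'$ in this case too.
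\end{proof}

\begin{rem}\label{sharp}
Let $n=2$. For a suitable $\kappa>0$ there is a nonnegative function, homogeneous of degree $1/2$, which is harmonic outside its zero set $\{|x_1|\le\kappa|x_2|,\ y=0\}$, see \cite{FR}. By symmetry, a multiple $u$ of it satisfies \eqref{fbc} on all four rays of the free boundary. So \eqref{inner} holds for vector fields supported away from the origin. Since $E(u,B_r)\le Cr^2$, cutting off $Y$ in $B_r$ produces an error $O(r)$. Thus $u$ is a critical point with $\Sigma(u)=\{0\}$. Adding $n-2$ dummy variables gives a critical point whose singular set is an $(n-2)$-plane.
\end{rem}

\begin{proof}[Proof of Theorem \ref{chi}]
Let $Z^\circ$ be the interior of $Z(u)$ in $\B_1$. Near $Z^\circ$ the function $u$ is smooth from each side and vanishes on $\{y=0\}$. By \eqref{rellich}, $T(u)[Y]=0$ for admissible $Y$ supported there. So $\chi$ is locally constant in $Z^\circ$.

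Let $G\subset Z^\circ$ be the open set where this constant is $1$. Then $\Theta=1$ on $G$ and $\p G\cap\B_1\subset F(u)$. By upper semicontinuity, $\p G\cap\B_1\subset\mathcal D$. We showed above that $\mathcal H^{n-1}(\mathcal D)=0$, so $\p G$ does not disconnect $\B_1$. Hence $G$ is empty or dense, and it is not dense because $u(\cdot,0)\not\equiv0$. Finally, $F(u)$ has Lebesgue measure zero by Theorem \ref{main}. Therefore $\chi=0$ a.e. in $Z(u)$.

The second statement follows from the first and Lemma \ref{compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reaction}]
We use the uniform estimate of Petrosyan, Shi and Sire \cite{PSS}: uniformly bounded nonnegative solutions of \eqref{Peps} are bounded in $C^{0,1/2}_{loc}(B_1)$, independently of $\eps$. So $u_\eps\to u$ locally uniformly, and $u$ is harmonic outside $Z(u)$. For $\varphi\ge0$, the equation gives
$$\int\varphi|\nabla u_\eps|^2\le\frac12\int u_\eps^2\Delta\varphi.$$
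Since $u$ satisfies \eqref{square}, the convergence is strong in $H^1_{loc}$. Set
$$\chi_\eps(x):=\frac8\pi\int_0^{u_\eps(x,0)/\eps}\beta(t)\,dt\in[0,1].$$
The function $u_\eps$ is $C^1$ up to $\B_1$ from each side. Integrating the divergence of \eqref{rellich} shows that $(u_\eps,\chi_\eps)$ satisfies condition (3) of Definition \ref{def}. As in Lemma \ref{compact}, $\chi_\eps\to\chi$ in $L^1_{loc}$ along a subsequence. Clearly $\chi=1$ outside $Z(u)$.

The measures $\Delta u_\eps=2\eps^{-1}\beta(u_\eps/\eps)\,\mathcal H^n\llcorner\B_1$ are locally bounded, because $u_\eps$ is bounded. Since $\beta>0$ in $(0,1)$, for each $\delta>0$ the set $\{\delta<\chi_\eps<1-\delta\}$ has locally measure $O(\eps)$. Hence $\chi\in\{0,1\}$ a.e. Thus $(u,\chi)$ is a variational solution, and Theorem \ref{main} applies.
\end{proof}

\end{document}
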